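# The connectivity of tropical moduli spaces is governed by primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moduli space $\Delta_g$ of genus $g$ tropical curves of volume one is known to be simply connected and rationally $(2g-2)$-connected. We determine its actual connectivity, up to a constant factor, for all $g$ outside a sparse set. The answer depends on the least $m$ for which $g/m$ is close to a prime. The connectivity tends to infinity along a set of genera of density one, is at most $(\log g)^5$ for all large $g$, and equals $2$ infinitely often. The lower bounds hold uniformly for all the weighted spaces $\Delta_{g,w}$.

## 1. Introduction

Let $w\in(\mathbb Q\cap(0,1])^n$ with $n\ge0$, and let $\Delta_{g,w}$ be the moduli space of $w$-stable tropical curves of genus $g$ and volume one. It is the dual complex of the divisor of singular curves in Hassett's space $\overline{\mathcal M}_{g,w}$. The unmarked space $\Delta_g$ is also the quotient of the curve complex by the mapping class group.

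### Previous results

Cerbu, Marcus, Peilen, Ranganathan and Salmon [CMPRS] showed that for $g\le 1$ these spaces are homotopy equivalent to wedges of spheres if two weights equal $1$. They noted that it was unknown whether $\Delta_g$ is simply connected. The following is now known in higher genus.

* Allcock, Corey and Payne [ACP] proved that $\Delta_g$ is simply connected, that $\Delta_3\simeq S^5$, and that $\Delta_4$ has torsion in its homology. The space $\Delta_2$ is contractible.
* Kannan, Li, Serpente and Yun [KLSY] proved that $\Delta_{g,w}$ is simply connected for all $g\geq1$.
* The space $\Delta_{g,n}$ is $(n-3)$-connected [CGP3], and $\Delta_{2,n}$ is $n$-connected [Ch].
* One has $\widetilde H_d(\Delta_g;\mathbb Q)=0$ for $d\le 2g-2$ [W, CGP1]. Boggi proved a similar rational statement for finite-index subgroups of the mapping class group; see [Pu].

For $g\ge5$, I know of no earlier result on the integral group $\pi_2(\Delta_g)$ or on the existence of torsion in $H_*(\Delta_g)$.

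### New results

Let $c(g,w)$ be the least $d$ with $\pi_d(\Delta_{g,w})\neq0$. By Hurewicz, it is also the least $d$ with $\widetilde H_d(\Delta_{g,w};\mathbb Z)\ne0$. Write $c(g)$ in the unmarked case. Define
$$\nu(g)=\min\Big\{m\ge1:\ \Big[\tfrac{g-1}{m},\ \tfrac{g-1}{m}+1\Big]\text{ contains a prime}\Big\}.$$

**Theorem A.** There are a constant $C$ and a set $\mathcal E\subset\mathbb N$ with $|\mathcal E\cap[1,x]|=O(x^{2/3})$ such that, for all $g\notin\mathcal E$,
$$\min\Big\{\nu(g),\ \tfrac1{400}(\log g)^2\Big\}\ \le\ c(g)\ \le\ \min\big\{3\nu(g)+3,\ C(\log g)^2\big\}.$$
The lower bound also holds for $c(g,w)$, for every $w$.

**Theorem B.** For large $x$, uniformly in $5\le d\le\log x$,
$$\#\{g\le x:\ \Delta_g\text{ is not $d$-connected}\}\asymp \frac{d\,x}{\log x}.$$
The upper bound also holds for the number of $g\le x$ such that some $\Delta_{g,w}$ is not $d$-connected.

**Theorem C.**

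1. $\Delta_g$ is $2$-connected for all $g\ge2$, and $\Delta_{g,w}$ is $2$-connected for all $g\ge4$ and all $w$.
2. This is sharp: $\pi_3(\Delta_g)$ has $p$-torsion when $g=p^5-2p^4+1$ and $p\ge5$ is prime.
3. $H_5(\Delta_p;\mathbb Z)$ has $p$-torsion for every prime $p\ge7$.

**Theorem D.** For every sufficiently large $g$, we have $c(g)\le(\log g)^5$, and $H_{c(g)}(\Delta_g;\mathbb Z)$ is a nonzero finite group. In particular, $\Delta_g$ is not homotopy equivalent to a wedge of spheres.

### Method

We filter the mod $p$ homology by the fixed loci of finite $p$-groups acting on graphs. These are quotients of the equivariant Outer spaces of Krstić and Vogtmann [KV]. The main step, Theorem 3.1, cancels most cells of each fixed locus. The surviving actions satisfy a restrictive Riemann–Hurwitz formula, which gives the lower bounds. For the upper bounds we construct classes that survive the filtration.

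The cancellation is a homological version, for arbitrary $p$-groups, of the reduction to "static orbigraphs" in the Euler characteristic computation of Chan, Faber, Galatius and Payne [CFGP]. Jensen [J] earlier used symmetries of order $p$ to study low-degree torsion in the ordinary cohomology of moduli spaces of graphs.

## 2. Reduction to fixed loci

Fix $g\ge3$, a weight vector $w$ and a prime $p$. Homology has coefficients in $\mathbb F_p$ unless stated otherwise. We write $Z^+$ for one-point compactification and $Z_{hH}=EH_+\wedge_HZ$ for pointed homotopy orbits. If $Z$ has no reduced homology below degree $i$, then neither does $Z_{hH}$, and $\widetilde H_i(Z_{hH})=\widetilde H_i(Z)_H$. We use this repeatedly.

A stable graph is *pure* if all its vertices have genus zero. Let $M^\circ_{g,w}\subset M^{\rm trop}_{g,w}$ be the open locus of pure curves, of arbitrary volume.

**Lemma 2.1.** $\widetilde H_{d+1}((M_{g,w}^\circ)^+)\cong\widetilde H_d(\Delta_{g,w})$, with any coefficients.

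*Proof.* We adapt [CGP2, Theorem 1.1]. Since $(M^{\rm trop}_{g,w})^+$ is the suspension of $\Delta_{g,w}$, it suffices to show that the non-pure locus has acyclic one-point compactification.

Call an edge a *tail* if it ends at an unmarked univalent vertex of genus one. Group the graphs according to the result of contracting all tails. Consider a graph without tails, with $a$ edges and total vertex genus $\gamma\ge1$. Each unit of vertex genus can independently be moved onto a tail. Its group therefore forms a quotient of $\mathbb R_{>0}^a\times\mathbb R_{\ge0}^\gamma$ by a finite group permuting the coordinates of each factor. The one-point compactification of this quotient is contractible. Contracting a non-tail edge lowers $a$, so filtering by $a$ finishes the proof. ∎

Choose a prime $\ell\equiv1+p\pmod{p^2}$ and put $G=\mathrm{GL}_g(\mathbb F_\ell)$. A *level structure* on a pure graph $\Gamma$ is an isomorphism $H_1(\Gamma;\mathbb F_\ell)\cong\mathbb F_\ell^g$. Automorphisms of $\Gamma$ act faithfully on $H_1(\Gamma;\mathbb Z)$, and hence on $H_1(\Gamma;\mathbb F_\ell)$ by Minkowski's lemma. So graphs with level structure are rigid.

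Let $X$ be the one-point compactification of the space of pure curves with level structure. It has one open cell $\mathbb R_{>0}^{E(\Gamma)}$, of dimension at least $g$, for each graph with level structure. After subdivision it is a finite $G$-CW complex, and $X/G=(M^\circ_{g,w})^+$.

For a subgroup $P\le G$, put $W_P=N_G(P)/P$. Choose an $N_G(P)$-CW complex $E$ with $E^P=\emptyset$ and with $E^H$ contractible for all proper subgroups $H<P$. Let $\widetilde E$ be its unreduced suspension, and set
$$\Phi_P=\widetilde E/P,\qquad T_P=(X^P\wedge\Phi_P)_{hW_P}.$$
In particular, $T_1=X_{hG}$ has no reduced homology below degree $g$. The next lemma is the standard method of adjacent families [tD].

**Lemma 2.2.**

(a) Up to homotopy, $X/G$ has a finite filtration with subquotients $T_P$, one for each conjugacy class of subgroups, in order of increasing $|P|$.

(b) $T_P$ is acyclic unless $P$ is a $p$-group.

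(c) Suppose that $\widetilde H_i(T_P)\ne0$, that $\widetilde H_{i-1}(T_{P'})=0$ for all $P'<P$, and that $T_{P''}$ is acyclic for all $P''>P$. Then $\widetilde H_{i-1}(\Delta_{g,w})\neq0$.

*Proof.* For a family $\mathcal F$ of subgroups, with universal space $E\mathcal F$, put $X(\mathcal F)=(E\mathcal F_+\wedge X)/G$. Suppose the family $\mathcal F'$ is obtained from $\mathcal F$ by adding the conjugates of $P$. Checking fixed sets shows that
$$\begin{array}{ccc}G\times_{N_G(P)}(EW_P\times E)&\longrightarrow&G\times_{N_G(P)}EW_P\\ \downarrow&&\downarrow\\ E\mathcal F&\longrightarrow&E\mathcal F'\end{array}$$
is a homotopy pushout of $G$-spaces. So the cofibre of $X(\mathcal F)\to X(\mathcal F')$ is $((EW_P)_+\wedge\widetilde E\wedge X)/N_G(P)$. Checking fixed sets again, we may replace $X$ by $X^P$. This proves (a).

If a Sylow $p$-subgroup $S$ of $P$ is proper, then $\widetilde E/S$ is contractible. The transfer then gives (b).

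For (c), let $\mathcal F_1$ consist of the subgroups conjugate into $P$. Let $\mathcal F_2$ consist of those that do not properly contain a conjugate of $P$. The composite $X(\mathcal F_1)\to X(\mathcal F_2)\to T_P$ is onto on $\widetilde H_i$, and $X(\mathcal F_2)\to X/G$ is a homology equivalence. Now apply Lemma 2.1. ∎

For a $p$-group $P$, let $\mathrm{Fr}(P)$ be its Frattini subgroup, and put $\operatorname{rk}P=\dim P/\mathrm{Fr}(P)$. As a pointed $P$-space, $\widetilde E$ is determined up to canonical homotopy equivalence by its fixed sets, which are $S^0$ for $P$ and contractible for proper subgroups. Hence $\mathrm{Aut}(P)$ acts on $\widetilde H_*(\Phi_P)$, and $W_P$ acts through conjugation. Proper subgroups of $P$ have proper image in $P/\mathrm{Fr}(P)$, so $\Phi_P\simeq\Phi_{P/\mathrm{Fr}(P)}$.

**Lemma 2.3.** Let $A=\mathbb F_p^r$ with $r\geq1$, and let $L\subset A$ be a line. Naturally for automorphisms preserving $L$,
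$$\widetilde H_*(\Phi_A)\cong\widetilde H_*(\Phi_{A/L})\otimes\widetilde H_{*-1}\Big(\coprod_KBL\Big),$$
where $K$ runs over the complements of $L$. Consequently:

* $\widetilde H_b(\Phi_A)=0$ for $b\le r$;
* the scalars $\mathbb F_p^\times$ have nonzero invariants in degree $r+2p-3$;
* if $r=1$, they have no invariants in lower degrees.

*Proof.* Let $\widetilde E'$ be the space $\widetilde E$ for $A/L$, and let $Z=\coprod_KE(A/K)$. A proper subgroup of $A$ either has proper image in $A/L$ or is one of the $K$. So the cofibre of $\widetilde E'\wedge Z_+\to\widetilde E'$ is a model for $\widetilde E$.

Since $A\cong A/L\times A/K$, the induced map of orbit spaces is the projection $\Phi_{A/L}\wedge(\coprod_KBL)_+\to\Phi_{A/L}$. This gives the formula. The consequences follow by induction, because $\lambda\in\mathbb F_p^\times$ acts on $H_b(BL)$ by $\lambda^{\lceil b/2\rceil}$ and preserves each $K$. ∎

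## 3. The homology of the fixed loci

Let $P\ne1$ be a $p$-subgroup of $G$. The open cells of $X^P$ correspond to *$P$-graphs*: pure graphs $\Gamma$ with level structure on which $P$ acts compatibly. The action is faithful and fixes every marked vertex.

Subdivide at its midpoint each edge that is reversed by an element of $P$, and put $\bar\Gamma=\Gamma/P$. The cell of $\Gamma$ is then $\mathbb R_{>0}^{E(\bar\Gamma)}$. By the stabilizers of cells of $\bar\Gamma$ we mean those of compatible lifts to $\Gamma$.

A *tip* is a univalent vertex of $\bar\Gamma$ whose marks, if any, have total weight at most $1$. Call $\Gamma$ *reduced* if:

* all edges have trivial stabilizer;
* the tips have nontrivial elementary abelian stabilizers $Q_1,\dots,Q_k$;
* all other vertices of $\bar\Gamma$ have trivial stabilizer, and so are unmarked and at least trivalent.

To *refine* a tip with stabilizer $Q$, choose a chain $1<Q^1<\dots<Q^s=Q$ with $s\geq1$. Replace the tip by a path whose vertices have these stabilizers in order. The old edge is attached at the vertex for $Q^1$, and the edge from $Q^j$ to $Q^{j+1}$ has stabilizer $Q^j$.

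Let $V\subset X^P$ be the union of the cells of all refinements of reduced graphs. Let $Y(Q)$ be the unreduced suspension of the poset of proper nontrivial subgroups of $Q=\mathbb F_p^r$. By the Solomon–Tits theorem, its reduced homology is the Steinberg module $\mathrm{St}(Q)$, of dimension $p^{r(r-1)/2}$, in degree $r-1$.

**Theorem 3.1.** The set $V$ is open, and the $W_P$-equivariant collapse $X^P\to V^+$ is a homology equivalence. The space $V^+$ has an invariant filtration whose subquotients are wedges of the spaces
$$S_\Gamma=S^{|E(\bar\Gamma)|}\wedge Y(Q_1)\wedge\dots\wedge Y(Q_k),$$
one for each reduced $\Gamma$.

*Proof.* We use the following terms for an arbitrary $P$-graph.

* A half-edge $\eta$ at a vertex $v$ of $\bar\Gamma$ is *descending* if $P_\eta\ne P_v$.
* An edge is *flat* if neither half is descending.
* An unmarked bivalent vertex is a *step* if exactly one of its half-edges is descending, and a *peak* if both are. By stability there is no third case.
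* A *fold edge* is a flat edge that meets a step.

By stability, the half-edge at a tip is descending.

*Step 1: contractions.* If an edge $e$ of $\bar\Gamma$ is a loop, or is descending at both ends, then its preimage contains a cycle. Contracting it leads to the base point. In all other cases $e$ joins distinct vertices $u,u'$ and is of one of three kinds.

(i) The edge $e$ is flat. Contracting it changes no stabilizers.

(ii) The edge $e$ is descending only at $u$, and $u'$ is a step. The merged vertex has the same stabilizer, marks, valence and pattern of descending half-edges as $u$. The flat edges are unchanged.

(iii) The edge $e$ is descending only at $u$, and $\operatorname{val}(u')\ge3$. All the other half-edges at $u'$ become descending at the merged vertex.

The list is complete because, when $e$ is descending only at $u$, the vertex $u'$ has proper stabilizer and so is unmarked.

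*Step 2: blocks.* Suppose $\Gamma$ has no fold edges. A *site* is a descending half-edge at a vertex that is neither a tip nor a step. The two half-edges at a peak count as one site.

To *fold* at a site $\eta$ at $v$, move $\eta$ to a new vertex joined to $v$ by a flat edge. The new vertex is a step. At a peak, the two choices of $\eta$ give the same graph. Folding at any set of sites preserves stability, since $v$ keeps its valence in $\bar\Gamma$ and is one of the following: at least trivalent, bivalent and marked, univalent with weight greater than $1$, or a peak that becomes a step. The fold edges of the result are exactly the new edges.

Conversely, a step meets at most one flat edge, and a tip meets none. So in any $P$-graph the fold edges form disjoint stars. Each star is either a single edge between two steps, or has steps as leaves and a centre that is neither a tip nor a step. Contracting these stars gives a graph without fold edges, from which the original is recovered by folding. By rigidity, the set of sites used is unique.

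The cells are thus partitioned into *blocks* $\mathbb R_{>0}^a\times\mathbb R_{\ge0}^s$, one for each graph without fold edges. Here $s$ is its number of sites, and $a$ is the number of non-fold edges of any quotient graph in the block.

Put $\beta=\prod_\eta[P_{v(\eta)}:P_\eta]$, the product being over all half-edges of $\bar\Gamma$. Both $\beta$ and $a$ are constant on blocks. Contracting a non-fold edge of kind (i) or (ii) preserves $\beta$ and lowers $a$. A contraction of kind (iii) multiplies $\beta$ by $[P_u:P_{u'}]^{\operatorname{val}(u')-2}>1$. Hence the lexicographic order on $(-\beta,a)$ filters $X^P$ by closed subspaces. The subquotients are wedges of one-point compactifications of blocks, and those with $s>0$ are contractible.

*Step 3: the remaining cells form an open set.* Call the graphs in blocks with $s=0$ *critical*. Equivalently, every vertex with a descending half-edge is a tip or a step and meets no flat edge. We claim that if the contraction of $\Gamma$ along $e$ is critical, then so is $\Gamma$.

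Kind (iii) cannot occur, since the merged vertex would have two descending half-edges. For kind (ii) the claim is immediate.

For kind (i), it suffices to show that neither end of $e$ has a descending half-edge. If one does, the merged vertex is a tip or a step, so it has weight at most $1$. By stability, both ends of $e$ are then at least bivalent. Thus the merged vertex is a step, and both ends are unmarked and bivalent. Each end then contributes a descending half-edge, a contradiction.

So the union $U$ of the critical cells is open. By Step 2, $X^P\to U^+$ is a homology equivalence.

*Step 4: the shape of a critical graph.* Leaving a step by its non-descending half-edge, one reaches a step or a tip with strictly larger stabilizer. Hence every step lies on a path ascending to a tip.

It follows that $\bar\Gamma$ consists of a connected *core*, whose vertices have no descending half-edges, with paths called *hairs* attached. Vertex stabilizers increase strictly along each hair towards its tip. There is one degenerate case, in which $\bar\Gamma$ is a path with one edge descending at both ends. We then regard the midpoint of that edge as the core.

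By Step 3, the only contractions that stay in $U$ are those of core edges and those of hair edges not meeting the core. Let $K_i<Q_i$ be the stabilizers of the first edge and the tip of the $i$th hair. The steps on that hair form an arbitrary chain in the open interval $(K_i,Q_i)$ of subgroups, and contraction deletes members of the chain.

Filter $U^+$ by the number $e_0$ of edges that meet the core. The subquotients are wedges of spaces $S^{e_0}\wedge\bigwedge_i\Sigma|(K_i,Q_i)|$, where $\Sigma$ is unreduced suspension.

If $K_i\not\supset\mathrm{Fr}(Q_i)$, the inequalities $H\le H\,\mathrm{Fr}(Q_i)\ge K_i\,\mathrm{Fr}(Q_i)$ contract the interval, as in [KT]. So we may discard all cells except those for which every $K_i$ contains $\mathrm{Fr}(Q_i)$. These cells form an open and closed subset of $U$.

For such a graph, each $K_i$ is normal in $Q_i$. After the steps are removed, any two adjacent edges of $\Gamma$ therefore have the same stabilizer. Since $\Gamma$ is connected and the action is faithful, this stabilizer is trivial. Thus the subset is exactly $V$. ∎

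Contractions within $V$ preserve the genus of $\bar\Gamma$, the conjugacy classes of the $Q_i$, and the monodromy of the $P$-cover over the core.

**Definition.** A *$p$-signature* of $g$ is a tuple $\sigma=(N;h;r_1,\dots,r_k)$ of integers with $N,h,k\ge0$ and $1\le r_i\le N$ such that
$$g-1=p^Nm-\sum_{i=1}^kp^{N-r_i},\qquad m:=h+k-1.\tag{1}$$
Its *height* is $N$, and its *cost* is $|\sigma|=m+\sum(r_i-1)$.

We have $m\ge1$ and $k\le m+1$. The positive number $m-\sum p^{-r_i}$ is therefore at least $1-2/p$, and also at least $1/4$. Hence
$$g-1\ge p^N\max\{1-2/p,\ 1/4\}.\tag{2}$$

A reduced graph has a signature, given by $|P|=p^N$, $h=b_1(\bar\Gamma)$ and $|Q_i|=p^{r_i}$. Equation (1) computes its Euler characteristic. If $\bar\Gamma$ has $v$ vertices other than tips, then it has $m+v$ edges and $3v+k\le2(m+v)$. So
$$m\le|E(\bar\Gamma)|\le3m.\tag{3}$$

By Theorem 3.1, up to homology $T_P$ is filtered by *pieces* $(S_\Gamma\wedge\Phi_P)_{hW_\Gamma}$, where $W_\Gamma\le W_P$ is the stabilizer of $\Gamma$. Lemma 2.3 now gives the following.

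**Corollary 3.2.** The piece of a reduced graph $\Gamma$ with signature $\sigma$ has reduced homology only in degrees at least
$$|E(\bar\Gamma)|+\sum(r_i-1)+\operatorname{rk}P+1\ \ge\ |\sigma|+\operatorname{rk}P+1.$$
If $g$ has no $p$-signature of height $N$, then $T_P$ is acyclic whenever $|P|=p^N$.

## 4. Lower bounds

**Lemma 4.1.** If $|P|=p$ and $h=0$, the piece of $\Gamma$ has no reduced homology in degrees below $\sqrt{8g}$.

*Proof.* Here $\Gamma$ is obtained from $P\times\bar\Gamma$ by identifying the $p$ copies of each tip, and $g=(p-1)m$. The kernel of the action of $W_\Gamma$ on $\bar\Gamma$ is $\mathrm{Aut}(P)=\mathbb F_p^\times$. This normal subgroup has order prime to $p$ and acts trivially on $S_\Gamma$. By Lemma 2.3 and (3), the piece has no reduced homology below degree $m+2(p-1)\ge\sqrt{8g}$. ∎

**Proposition 4.2.** If $g\ge4$, then $\widetilde H_i(T_P)=0$ for all $P$ and all $i\le3$.

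*Proof.* We may assume that $P$ is a nontrivial $p$-group. By Corollary 3.2, a piece contributing in these degrees has $|E(\bar\Gamma)|=1$ and $P$ cyclic. Then $\bar\Gamma$ is an edge joining two tips. Their stabilizers generate $P$, so $|P|=p$. Lemma 4.1 excludes this case. ∎

Together with Lemmas 2.1 and 2.2, simple connectivity, and the known homotopy types of $\Delta_2$ and $\Delta_3$, this proves **Theorem C(1)**.

Let $\mathcal E_1$ be the set of $g$ that have, for some prime, a signature of height at least $2$ and cost at most $(\log g)^2/400$.

**Proposition 4.3.** We have $|\mathcal E_1\cap[1,x]|=O(x^{2/3})$. If $g\ge4$ and $g\notin\mathcal E_1$, then $c(g,w)\ge\min\{\nu(g),(\log g)^2/400\}$ for all $w$.

*Proof.* By (2), there are $O(\sqrt x)$ choices of $p^N$. Put $Z=(\log x)^2/400$. Then $m\le Z$ and $\sum r_i\le Z+1$. An integer $n$ has at most $\exp(\pi\sqrt{2n/3})$ partitions, so there are $O(x^{0.13})$ choices of $m$ and of the multiset of the $r_i$. These data determine $g$, which proves the first claim.

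Now suppose $d=c(g,w)<(\log g)^2/400$. Choose $p$ with $\widetilde H_d(\Delta_{g,w};\mathbb F_p)\ne0$. Then $\widetilde H_{d+1}(T_P)\ne0$ for some $p$-group $P$, and $P\neq1$ because $d+1<g$. A contributing piece has a signature of cost at most $d$. Its height is $1$ because $g\notin\mathcal E_1$, and $h\ge1$ by Lemma 4.1. Thus $g-1=pm-k$ with $0\le k\le m$, and so $\nu(g)\le m\le d$. ∎

From now on there are no marked points.

## 5. Torsion in $\pi_3$

*Proof of Theorem C(2).* Consider the Lie algebra over $\mathbb F_p$ with basis $x,y,e_3,e_4,e_5$ and nonzero brackets
$$[x,y]=e_3,\qquad[x,e_3]=e_4,\qquad[x,e_4]=[y,e_3]=e_5.$$
It has class $4<p$. The Lazard correspondence gives a group $P$ of order $p^5$ with the same automorphisms, generated by the subgroups $Q_1=\langle x\rangle$ and $Q_2=\langle y\rangle$ of order $p$.

No automorphism interchanges $Q_1$ and $Q_2$, since $[y,[x,y]]$ is central and $[x,[x,y]]$ is not. If an automorphism sends $x\mapsto ax$ and $y\mapsto by$, the two expressions for $e_5$ force $b=a^2$.

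Let $\Gamma$ be the coset graph with edge set $P$ and vertex set $P/Q_1\sqcup P/Q_2$. It has genus $g=p^5-2p^4+1$. A level structure embeds $P$ in $G$ and makes $\Gamma$ a reduced $P$-graph. Its cell is a connected component of $V$, so its piece $(S^1\wedge\Phi_P)_{hW_\Gamma}$ gives a direct summand of $\widetilde H_*(T_P)$.

Since $P$ is transitive on edges, each element of $W_\Gamma$ has a representative preserving $\{Q_1,Q_2\}$. Hence $W_\Gamma$ acts on $A=P/\mathrm{Fr}(P)$ through matrices $\operatorname{diag}(a,a^2)$.

Apply Lemma 2.3 with $L=\langle y\rangle$. The complements $\langle x+ty\rangle$ are permuted by $t\mapsto at$. So $\widetilde H_3(\Phi_P)$ is a character of $\mathbb F_p^\times$ tensored with the regular representation. It has nonzero coinvariants under every subgroup, and therefore $\widetilde H_4(T_P)\neq0$.

By (2), there is no signature of height greater than $5$. Proposition 4.2 and Lemma 2.2(c) give $H_3(\Delta_g;\mathbb F_p)\ne0$. Since $\Delta_g$ is $2$-connected and $H_3(\Delta_g;\mathbb Q)=0$, the group $\pi_3(\Delta_g)$ has $p$-torsion. ∎

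## 6. Symmetries of order $p$

Assume in this section that
$$g<(p-1)^2,\qquad g-1=pm-k,\qquad0\le k\le m,\qquad h=m+1-k.$$
By (2), there is no signature of height at least $2$. Every signature of height $1$ has fewer than $p$ tips, and the number of tips is congruent to $1-g$ modulo $p$. So there is only one such signature. Also $1\le h\le p-2$.

A *hairy graph* is a connected graph of genus $h$ with $k$ unlabelled univalent vertices and with all other vertices at least trivalent. Its automorphism group has order prime to $p$: an element of order $p$ would fix the univalent vertices and act trivially on integral homology.

Let $\mathcal K$ be the graph complex over $\mathbb F_p$ generated by hairy graphs $\bar\Gamma$ equipped with an orientation of $\mathbb R^{E(\bar\Gamma)}$ and a class $\varphi\in H^1(\bar\Gamma;\mathbb F_p)$. If $k=0$ we require $\varphi\ne0$. Isomorphic generators are identified, and reversing the orientation changes the sign. The degree is the number of edges. The differential contracts non-loop edges other than hairs.

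The group $\mathbb F_p^\times$ acts by scaling $\varphi$. Let $\mathcal K(j)$ be the coinvariants of $\mathcal K$ twisted by the character $\lambda\mapsto\lambda^j$.

**Proposition 6.1.** For $d\le g-2$,
$$\widetilde H_d(\Delta_g;\mathbb F_p)\cong\bigoplus_{b\ge1}H_{d-b}\big(\mathcal K(\lceil b/2\rceil)\big).$$

*Proof.* Let $P$ be a subgroup of order $p$ with $V\ne\emptyset$. In $\mathbb F_\ell^g=H_1(\Gamma;\mathbb F_\ell)$, the eigenspace $H_\chi$ of each nontrivial character $\chi:P\to\mu_p\subset\mathbb F_\ell^\times$ has dimension $m$. So all such $P$ are conjugate. Lemmas 2.1 and 2.2 give $\widetilde H_d(\Delta_g)\cong\widetilde H_{d+1}(T_P)$ for $d\le g-2$.

We have $N_G(P)=C_G(P)\rtimes\mathrm{Aut}(P)$. Writing $P$ additively, define
$$\delta:C_G(P)\to P,\qquad\delta(c)=\sum_{\chi\ne1}\chi^{-1}\big(\det(c|H_\chi)^{(\ell-1)/p}\big),$$
where $\chi^{-1}:\mu_p\to P$ is the inverse map. This homomorphism is $\mathrm{Aut}(P)$-equivariant. On $P$ it is multiplication by $(p-1)m(\ell-1)/p$, which is a unit modulo $p$. Hence $N_G(P)=(P\times W_0)\rtimes\mathbb F_p^\times$, where $W_0=\ker\delta$.

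We may therefore take $E=EP$, with $W_0$ acting trivially. This gives
$$\widetilde H_*(T_P)\cong\big(\widetilde H_*((V^+)_{hW_0})\otimes\widetilde H_{*-1}(BP)\big)_{\mathbb F_p^\times}.$$
The $W_0$-orbits of cells of $V$ are the isomorphism classes of pairs $(\bar\Gamma,\varphi)$, where $\varphi$ classifies the cover away from the tips. The stabilizers are the groups $\mathrm{Aut}(\bar\Gamma,\varphi)$, of order prime to $p$. So $\mathcal K$ computes $\widetilde H_*((V^+)_{hW_0})$. ∎

To show that these groups are nonzero, we use [CFGP, Theorem 1.1 and §3]. Let $x_d$ be the power sum symmetric functions, and put $y_d=1+x_d$. For $h\ge2$, let $z_h$ be the generating function of the $S_n$-equivariant Euler characteristics of $\widetilde H_{*-1}(\Delta_{h,n};\mathbb Q)$. Then
$$z_h=\sum_\Theta\frac{(-1)^{|E(\Theta)|}}{|\mathrm{Aut}\,\Theta|}\sum_{\tau\in\mathrm{Aut}\,\Theta}\operatorname{sgn}(\tau_E)\,y(\tau).\tag{4}$$
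Here $\Theta$ runs over the pure stable graphs of genus $h$. The monomial is $y(\tau)=\prod y_d^{c_d}$, where $H_0(\Theta;\mathbb Q)-H_1(\Theta;\mathbb Q)=\sum c_d\,\mathbb Q[\mathbb Z/d]$ as a virtual representation of $\tau$. It therefore records the eigenvalues of $\tau$ on $H_1$. Moreover,
$$z_h=\sum\frac{(-1)^{\kappa-r}(\kappa-1)!\,B_r}{r!}\,M^{r-1}\prod_{q\mid(M,d_1,\dots,d_s)}(1-q^{-r})\ \ y_M^{-\kappa}\prod_{i=1}^s\frac{(\mu(M/d_i)\,y_{d_i})^{a_i}}{a_i!}.\tag{5}$$
In (5), $B_r$ is a Bernoulli number, $\mu$ is the Möbius function and $q$ is prime. The sum is over $\kappa,M\ge1$, $r,s\ge0$, proper divisors $d_1<\dots<d_s$ of $M$, and $a_i\ge1$, subject to
$$\sum a_i+r=\kappa+1,\qquad \sum a_id_i+h-1=\kappa M.$$
One always has $M\le2h+2$.

Different terms of (5) have different monomials. So, by (4), each nonzero term comes from an actual automorphism $\tau$. For this $\tau$, every eigenvalue other than $1$ has multiplicity at most $\kappa$, with equality for the primitive $M$th roots of unity. In particular, $\kappa\le h/2$ if $M\ge3$.

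**Proposition 6.2.** If $h=1$ or $p>26h^7$, then $\mathcal K(1)$ or $\mathcal K(2)$ has nonzero homology.

*Proof.* A generator with two hairs at one vertex is zero, since exchanging the hairs reverses the orientation and fixes $\varphi$.

If $h=1$, only the $k$-gon with a hair at each vertex remains. Its rotations preserve $\varphi$ and the orientation. Its reflections negate $\varphi$ and multiply the orientation by $(-1)^{k-1}$. So $H_{2k}(\mathcal K(j))\neq0$ for $j\equiv k-1\pmod 2$.

Let $h\ge2$. The remaining hairy graphs arise from stable graphs $\Theta$ by attaching at most one hair at each vertex and any number along each edge. A hair at a vertex adds one edge. An edge carrying $i$ hairs is replaced by $2i+1$ edges, on which its reversal acts with sign $(-1)^i$.

So the oriented hair placements span the representation
$$\det(E(\Theta))\otimes\bigoplus_{a+b=k}\Lambda^aC_0(\Theta)\otimes\mathrm{Sym}^bC_1(\Theta),$$
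where the $(a,b)$ summand has parity $|E(\Theta)|+a$. The supertrace of $\tau$ on it, computed in characteristic zero, is $(-1)^{|E(\Theta)|}\operatorname{sgn}(\tau_E)s_k(\tau)$, where
$$s_k(\tau)=[t^k]\,\frac{1-t}{\det(1-t\tau\mid H_1)}.$$
Since the eigenvalues of $\tau$ have modulus one, $|s_k(\tau)|\le S:=|s_k(-I)|$, and $S>0$.

All the groups involved have order prime to $p$, so Brauer characters compute dimensions of coinvariants. The class $\varphi=0$ does not contribute for $j=1,2$. Let $\omega:\mathbb F_p^\times\to\mathbb C^\times$ be the Brauer lift, and let $n_\lambda(\tau)$ be the multiplicity of the eigenvalue $\lambda$ on $H^1(\Theta;\mathbb F_p)$. By (4),
$$(p-1)\big(\chi(\mathcal K(2))-\chi(\mathcal K(1))\big)=\sum_{c\,y(\tau)}c\,s_k(\tau)\sum_{\lambda\ne1}\big(\omega(\lambda)^2-\omega(\lambda)\big)\big(p^{n_\lambda(\tau)}-1\big),$$
where the outer sum is over the terms $c\,y(\tau)$ of (5). Since $M<p$, distinct eigenvalues stay distinct modulo $p$. We estimate the contributions in absolute value, using $|B_r|/r!\le2^{-r}$.

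* The term with $M=1$ contributes zero.
* The term with $M=2$ and $r=0$ has $\tau=-I$ and $|c|=1/(2h(h+1))$. It contributes $S(p^h-1)/(h(h+1))\ge Sp^h/(2h^2)$.
* The terms with $M=2$ and $r\ge1$ have $\kappa=h-r$ and $|c|\le h^r$. Together they contribute at most $2S\sum_{r\ge1}h^rp^{h-r}\le4Sh\,p^{h-1}$.
* There are at most $h^2$ pairs $(M,\kappa)$ with $M\ge3$. For each pair, the multinomial theorem gives $\sum|c|\le3(\kappa-1)!\,M^\kappa\le3(2h^2)^{h/2}$, and each inner sum is at most $2hp^{h/2}$. Together they contribute at most $6Sh^3(2h^2p)^{h/2}\le12Sh^5p^{h-1}$.

When $p>26h^7$, the second contribution exceeds the sum of the others. So the two Euler characteristics differ. ∎

For $g=p\ge7$ we have $h=k=1$ and $H_2(\mathcal K(2))=\mathbb F_p$, while $\mathcal K(1)=0$. By Proposition 6.1, the first nonzero reduced mod $p$ homology of $\Delta_p$ is in degree $5$. The rational homology vanishes there, which proves **Theorem C(3)**. The graph responsible is the wheel with $p$ spokes.

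In general, $\mathcal K$ lives in degrees at most $3m$. Taking $b=1$ or $b=3$ in Proposition 6.1 gives the following.

**Corollary 6.3.** If $(p-1)m\le g-1\le pm$ for a prime $p>26(m+1)^7$, then $c(g)\le3m+3$.

## 7. Elementary abelian groups of large rank

Corollary 6.3 needs a prime near $g/m$. We now construct classes without that assumption.

**Lemma 7.1.** If $k\ge h+4$, then $(M^\circ_{h,k})^+$ has nonzero reduced rational homology.

*Proof.* This space is homotopy equivalent to the suspension of $\Delta_{h,k}$. That is clear for $h=0$, and follows from [CGP2, Theorem 1.1] for $h\geq1$. For $h\le1$, the space $\Delta_{h,k}$ is homotopy equivalent to a nonempty wedge of spheres [V; CGP2, Theorem 1.2].

For $h\ge2$, write $k=i+2j$ with $i\in\{h,h+1\}$ and $j\ge1$. The monomial $x_1^ix_2^j$ occurs in the term $y_1^{h+1}y_2^{-h}$ of (5). Any other term containing it would have $M\ge3$, $d_1=1$ and $h\le a_1\le\kappa+1\le h/2+1$. This forces the term to be $y_1^2y_3^{-1}$, which does not involve $x_2$. So the degree $k$ part of $z_h$ is nonzero. ∎

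**Proposition 7.2.** Let $p$ be odd, let $\sigma=(N;h;r_1,\dots,r_k)$ be a $p$-signature of $g$, and put
$$D=3m+\sum(r_i-1)+N+2p.$$
Assume that:

(a) $g$ has no $p$-signature of height greater than $N$;

(b) $h+4\le k\le p^{N-1}$, and the $r_i$ take at least $126$ distinct values in $[N/8,N/2]$;

(c) every $p$-signature $\sigma'$ of height $N'<N$ satisfies $|\sigma'|+N'\ge D$.

Then $c(g)\le D$.

*Proof.* Condition (b) forces $N>300$. Let $P=\mathbb F_p^N$.

*Step 1: a rigid configuration.* We choose subspaces $Q_i\subset P$ of dimension $r_i$ with three properties:

* they span $P$;
* for $i\ne j$, we have $Q_i=Q_j$ exactly when $r_i=r_j\ge N/8$;
* only scalars preserve the set $\{Q_i\}$.

Write $P=U_1\oplus U_2\oplus L$, with $U_1=U_2=\mathbb F_p^{\lfloor N/2\rfloor}$ and $\dim L\le1$. Consider $U_1$, $U_2$, the diagonal, and the graphs of two matrices that generate the full matrix algebra. If $L\ne0$, add $L$ and a line spanned by the sum of nonzero vectors of $L$ and $U_1$. These at most seven subspaces span $P$, and only scalars preserve each of them.

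Each of them is a sum of at most nine subspaces of dimension at most $N/8$. Each of those is the intersection of two subspaces of any prescribed dimensions in $[N/8,N/2]$. This uses at most $7\cdot9\cdot2=126$ subspaces, and by (b) we may give them distinct dimensions from among the $r_i$. Take them as the $Q_i$ of those dimensions.

Choose the remaining $Q_i$ subject to the second property. This is possible because there are at least $p^{N-1}\ge k$ subspaces of each dimension from $1$ to $N-1$. A linear automorphism preserving $\{Q_i\}$ fixes each $Q_i$ of dimension at least $N/8$, so it is scalar.

Let $S\le S_k$ be the group of permutations $\pi$ with $Q_{\pi(i)}=Q_i$ for all $i$. A repeated subspace has $\dim\mathrm{St}(Q_i)\ge p^N\geq k$. Taking a tensor product of distinct basis vectors shows that the reduced homology $\bigotimes\mathrm{St}(Q_i)$ of $Y=\bigwedge Y(Q_i)$ has a nonzero free $\mathbb F_p[S]$-summand.

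*Step 2: a summand of $T_P$.* Take a hairy graph $\bar\Gamma$ of genus $h$ with $k$ labelled hairs. In $P\times\bar\Gamma$, identify the copies of the $i$th tip along the cosets of $Q_i$. The result is connected and has genus $g$. A level structure on one such graph embeds $P$ in $G$. The $P$-module $H_1(-;\mathbb F_\ell)$ is the same for all these graphs, so they all occur as reduced $P$-graphs.

Let $V'\subset V$ consist of these graphs, with all compatible level structures, and their refinements. It is the locus where the quotient has genus $h$, the tip stabilizers are the $Q_i$, and the cover of the core is trivial. So $V'$ is open and closed in $V$, and its $W_P$-translates are equal or disjoint. By Step 1, its stabilizer $W'$ consists of the elements that act on $P$ by scalars.

Labelling the hairs compatibly with the $Q_i$ gives a principal $S$-bundle $\widetilde V\to V'$. Let $\widetilde V_0\subset\widetilde V$ be the locus of reduced graphs. Since $P$ is abelian, the chain of subgroups on a hair does not depend on a choice of lift. Hence $\widetilde V^+=\widetilde V_0^+\wedge Y$, and $W'$ acts trivially on $Y$. Therefore $\widetilde H_*(T_P)$ has as a summand the reduced homology of
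$$(V'^+\wedge\Phi_P)_{hW'}\simeq(B\wedge Y)_{hS},\qquad B=(\widetilde V_0^+\wedge\Phi_P)_{hW'}.$$

*Step 3: the homology of $B$.* Consider the spectral sequence
$$E^2_{a,b}=\widetilde H_a^{W'}\big(\widetilde V_0^+;\widetilde H_b(\Phi_P)\big)\ \Longrightarrow\ \widetilde H_{a+b}(B).$$
The coefficients split into characters of $\mathbb F_p^\times$. In the stabilizer of each cell, the kernel of the action on $\bar\Gamma$ is a copy of $\mathbb F_p^\times$, acting by scalars on the first factor of $P\times\bar\Gamma$. So the nontrivial characters contribute nothing, and
$$E^2_{a,b}=\widetilde H_a\big((\widetilde V_0^+)_{hW'}\big)\otimes\widetilde H_b(\Phi_P)^{\mathbb F_p^\times}.$$

Now $\widetilde V_0/W'=M^\circ_{h,k}\times\mathbb R_{>0}^k$, which has dimension at most $3m$. By Lemma 7.1, the space $(\widetilde V_0^+)_{hW'}$ has nonzero reduced rational homology in some degree $a\le3m$. It has finite type, so the same holds modulo $p$. By Lemma 2.3, the second factor is nonzero for some $b\le N+2p$. The lowest corner of the $E^2$ page survives, so $B$ has nonzero reduced homology in a degree at most $3m+N+2p$.

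*Step 4: conclusion.* The lowest nonzero reduced homology group of $B\wedge Y$ has nonzero $S$-coinvariants, by the free summand in Step 1. Thus $\widetilde H_i(T_P)\ne0$ for some $i\le D$.

A proper subgroup $P'<P$ of order $p^{N'}$ has rank $N'$. By (c) and Corollary 3.2, $T_{P'}$ has no reduced homology in degrees up to $D$. This includes $P'=1$, since the signature of height zero has cost $g-1$. By (a), $T_{P''}$ is acyclic for all $P''>P$. Lemma 2.2(c) finishes the proof. ∎

### Signatures and digits

Write $1-g=\sum_{a\ge0}\delta_ap^a$ in $\mathbb Z_p$, with $0\le\delta_a<p$. Put
$$m_N=\Big\lceil\frac{g-1}{p^N}\Big\rceil,\qquad s_N=\sum_{a<N}\delta_a,\qquad h_N=m_N+1-s_N,\qquad\rho_N=\sum_{a<N}\delta_a(N-1-a).$$
The sequence $h_N$ is non-increasing, starts at $g$ and tends to $-\infty$. If $h_N\ge0$, taking $\delta_a$ of the $r_i$ equal to $N-a$, for each $a<N$, gives the *digit signature* of height $N$. It has $h=h_N$ and $m=m_N$.

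Every signature of height $N$ satisfies
$$h\le h_N,\qquad m\ge m_N,\qquad\sum(r_i-1)\ge\rho_N.\tag{6}$$
To see this, repeat the following moves: replace $p$ equal values $r\ge2$ by one value $r-1$, or delete $p$ values $1$ and lower $m$ by one. Each move preserves (1), raises $h$ by $p-1$, and increases neither $m$ nor $\sum(r_i-1)$. The process ends at the digit signature.

To *normalize* a signature, apply the reverse of the second move until $h\le p-2$. This preserves $\sum(r_i-1)$ and, for odd $p$, at most doubles $m$.

**Proposition 7.3.** We have $c(g)=O((\log g)^2)$ outside a set $\mathcal E_2$ with $|\mathcal E_2\cap[1,x]|=O(x^{2/3})$.

*Proof.* Take $p=17$, and let $N$ be maximal with $h_N\ge0$. Then $p^N\le4g$ by (2). Since $h_{N+1}<0$, we have $m_N\le p\,m_{N+1}\le p^2(N+1)$.

Let $\mathcal E_2$ consist of those $g$ with fewer than $126$ nonzero digits $\delta_a$ in the range $N/2\le a\le7N/8$. The integer $g$ is determined by $N$, $m_N$ and $\delta_0,\dots,\delta_{N-1}$. So $|\mathcal E_2\cap[1,x]|\le x^{5/8+o(1)}$.

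For $g\notin\mathcal E_2$, normalize the digit signature of height $N$. Condition (a) follows from (6). Condition (b) holds because $h\le15$ and $126\le k\le2m_N+1$. Also
$$D\le6m_N+\rho_N+N+34=O(N^2).$$

For $1\le t\le N$, we have $m_{N-t}\ge17^t(m_N-1)$ and $\rho_{N-t}\ge\rho_N-ts_N$. Moreover $126\le s_N\le m_N+1$. By (6), a signature $\sigma'$ of height $N-t$ therefore satisfies
$$|\sigma'|+N-t\ \ge\ \rho_N+N+t(16m_N-19)\ \ge\ D.$$
This is condition (c), and Proposition 7.2 applies. ∎

*Proof of Theorem D.* Put
$$L=\log g,\qquad N+1=\Big\lfloor \frac{L}{3\log L}\Big\rfloor,\qquad y=\Big(\frac{g-1}{8N}\Big)^{1/(N+1)}\sim L^3.$$
The interval $[y,2^{1/(N+1)}y]$ has length $\asymp L^2\log L$, which exceeds $y^{2/3}$ for large $g$. The prime number theorem holds in intervals of this length [I], so the interval contains $\gg L^2$ primes.

Each of the integers $g-1+i$ with $0\le i\le8N+1$ has $O(N)$ prime factors of size at least $y$. Since $N^2=o(L^2)$, some prime $p$ in the interval divides none of them. For this prime,
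$$4N\le\frac{g-1}{p^{N+1}}\le8N,\qquad\delta_0>8N+1.$$
Thus $h_{N+1}<0$, and condition (a) of Proposition 7.2 holds. On the other hand, $h_N\ge4Np-(p-1)N\ge3Np$.

To the digit signature of height $N$, add $p-1$ copies of each of $1,\dots,N-1$ and $p$ copies of $N$. Equation (1) is preserved if we raise $m$ by one, and this lowers $h$ by $(p-1)N$. Now normalize.

The result has $m=O(Np)$, $h\le p-2$ and $(p-1)N\le k\le m+1$, and every value $1,\dots,N$ occurs among the $r_i$. So (b) holds for large $g$, and $D=O(pN^2)$. Any signature of smaller height has cost at least $4Np^2$. Since $p/N\to\infty$, condition (c) holds as well.

Hence $c(g)\le D=o(L^5)$. The reduced rational homology of $\Delta_g$ vanishes in this range, so $H_{c(g)}(\Delta_g;\mathbb Z)$ is finite and nonzero. ∎

## 8. Proofs of Theorems A and B

*Proof of Theorem A.* Let $\mathcal E$ be the union of $\mathcal E_1$, $\mathcal E_2$ and a sufficiently large finite set. Proposition 4.3 gives the lower bound, and Proposition 7.3 gives $c(g)\le C(\log g)^2$. If $3\nu(g)+3\le C(\log g)^2$ and $g$ is large, then the prime in the definition of $\nu(g)$ exceeds $26(\nu(g)+1)^7$. Corollary 6.3 then gives $c(g)\le3\nu(g)+3$. ∎

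*Proof of Theorem B.* Suppose $\sqrt x\le g\le x$, $g\notin\mathcal E_1$ and $c(g,w)\le d$ for some $w$. For large $x$, Proposition 4.3 gives $\nu(g)\le d$. The number of such $g$ is at most
$$\sum_{m\le d}(m+1)\,\pi(x/m+1)\ll \frac{d\,x}{\log x}.$$
This proves the upper bound.

For $d=5$, the lower bound follows from Theorem C(3). For $d\ge6$, put $M=\lfloor(d-3)/3\rfloor$. Let $R(g)$ count the integers $m\in(M/2,M]$ for which $\lceil(g-1)/m\rceil$ is prime. If $g\ge\sqrt x$ and $R(g)>0$, then $c(g)\le d$ by Corollary 6.3. The prime number theorem gives $\sum_{g\le x}R(g)\asymp Mx/\log x$.

For the second moment, take $m\ne m'$ with greatest common divisor $e$. Fix the residues $k\in[0,m)$ and $k'\in[0,m')$ of $1-g$, so that $e\mid k-k'$. On this residue class of $g$, the two ceilings are linear forms in one integer variable, with leading coefficients $m'/e$ and $m/e$ and determinant $\pm(k-k')/e$.

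If $k=k'$, they are both prime at most once. Otherwise, put $f(n)=(n/\phi(n))^2$. By the upper bound sieve for two linear forms [HR, Theorem 2.3], the number of $g\le x$ in the class for which both are prime is
$$\ll f(m)f(m')f(|k-k'|)\,\frac{e\,x}{mm'(\log x)^2}.$$
The function $f$ is submultiplicative, and $f$ and $f^2$ have bounded mean values. Summing over $k$ and $k'$ therefore gives $O\big(f(m)^2f(m')\,x/(\log x)^2\big)$. Summing over $m$ and $m'$ gives
$$\sum_{g\le x}R(g)^2\ll\frac{Mx}{\log x}+\frac{M^2x}{(\log x)^2}\ll\frac{Mx}{\log x}.$$
By Cauchy–Schwarz, $R(g)>0$ for $\gg Mx/\log x$ integers $g\le x$. ∎
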